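\documentclass[a4paper,10pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true, citecolor=red]{hyperref}
\usepackage[margin=3.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\R}{\mathbb R}
\newcommand{\flow}{\varphi}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\title{Detecting suspensions from pairs of orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fenley, Mann and Potrie recently disproved Verjovsky's conjecture that codimension one Anosov flows in dimension at least four are suspensions. Their examples have closed orbits which are freely homotopic to the inverses of other closed orbits. We prove that this is the only obstruction: a codimension one Anosov flow with no such orbits is orbit equivalent to the suspension of a toral automorphism. This answers a question of Barthelm\'e, Bonatti, Gogolev and Rodriguez Hertz in codimension one, and hence for all Anosov flows on $4$-manifolds. Moreover, in dimension at least four, a codimension one flow which is not a suspension has exponentially many such orbits.
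\end{abstract}
\maketitle

\section{Introduction}

An Anosov flow has \emph{codimension one} if its strong stable or strong unstable bundle is one-dimensional. Verjovsky \cite{Ver74} proved that such flows are transitive in dimension at least four, and the conjecture that bears his name predicted that they are all orbit equivalent to suspensions of toral automorphisms. Fenley, Mann and Potrie \cite{FMP26} have now found counterexamples, on circle bundles over hyperbolic $3$-manifolds. This leaves the problem of deciding which codimension one flows are suspensions.

There is an evident obstruction. A suspension has a cohomology class which is positive on every closed orbit, so no closed orbit is freely homotopic to the inverse of a closed orbit. In dimension three there is no other obstruction, by work of Barbot \cite{Bar95} and Fenley \cite{Fen98}. Barthelm\'e, Bonatti, Gogolev and Rodriguez Hertz asked whether the same is true in higher dimensions \cite[Question 1.8]{BBGH21}. Theirs is the first of three linked questions, and the examples of \cite{FMP26} answer the other two in the negative. In this work we answer the first one positively for codimension one flows. We record unstable segments using the description of a flow by pairs of orbits on a common leaf, due to Barthelm\'e, Fenley and Mann \cite{BFM25}.

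Manifolds are closed and connected throughout, and flows are smooth. By structural stability, the results extend to flows of $C^1$ vector fields.

\subsection*{Statement of results}

\begin{definition}
Two periodic orbits, possibly equal, are \emph{anti-homotopic} if a positive iterate of one is freely homotopic to a negative iterate of the other.
\end{definition}

\begin{theorem}\label{thm_main}
A codimension one Anosov flow on a manifold of dimension at least four is orbit equivalent to the suspension of a hyperbolic toral automorphism if and only if it has no pair of anti-homotopic periodic orbits.
\end{theorem}

There is no hypothesis on the fundamental group, on invariant volumes, or on the regularity or leaf spaces of the invariant foliations. Every Anosov flow on a $4$-manifold has codimension one, so the question of \cite{BBGH21} is settled in that dimension:

\begin{corollary}\label{cor_dim4}
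An Anosov flow on a $4$-manifold either has a pair of anti-homotopic periodic orbits, or is orbit equivalent to the suspension of a hyperbolic automorphism of $\mathbb T^3$.
\end{corollary}

Both alternatives occur, the first by \cite{FMP26}. We deduce Theorem \ref{thm_main} from a quantitative statement. Let $N_\flow(t)$ be the number of periodic orbits of $\flow$, of least period at most $t$, which are anti-homotopic to some periodic orbit.

\begin{theorem}\label{thm_growth}
Let $\flow$ be a codimension one Anosov flow on a manifold of dimension at least four. If $\flow$ has no global cross section, then
\[ \liminf_{t\to\infty} \frac1t \log N_\flow(t) > 0. \]
\end{theorem}

Thus Verjovsky's conjecture holds for every flow with finitely many, or subexponentially many, such orbits. As another consequence, the cohomology class in Schwartzman's criterion for a cross section \cite{Sch57} may be replaced by much softer objects.

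\begin{corollary}\label{cor_soft}
Let $\flow$ be a codimension one Anosov flow on a manifold $M$ of dimension at least four. Suppose that either
\begin{enumerate}[label=(\roman*)]
\item some homogeneous quasimorphism of $\pi_1(M)$ is positive on every periodic orbit, or
\item $\pi_1(M)$ has an orientation preserving action on $\R$ in which each element representing a periodic orbit moves every point to the right.
\end{enumerate}
Then $\flow$ is orbit equivalent to the suspension of a hyperbolic toral automorphism.
\end{corollary}

\begin{remark}
We do not answer the question of \cite{BBGH21} when both strong bundles have dimension at least two. Nor do we classify the codimension one flows which are not suspensions.
\end{remark}

\subsection*{Earlier work}
Verjovsky's conjecture is known when the fundamental group is solvable \cite{Pla81,Mat93}, under regularity assumptions on the invariant bundles \cite{Ghy88,Sim97}, and under a hypothesis on perturbations of the time one map \cite{BG10}. Closest to our work are the results of Barbot and Fenley. When the stable leaf space in the universal cover is Hausdorff, Theorem \ref{thm_main} follows from a theorem of Solodov, by the argument used in \cite{Bar95}. In dimension three, the non-Hausdorff case follows from Fenley's theorem that nonseparated leaves are periodic \cite{Fen98}. The proof of that theorem uses the planarity of the orbit space, and we do not know whether it holds in higher dimensions. We borrow two ideas from it: product regions cannot be too large, and only finitely many pairs of nonseparated leaves are visible from a bounded region.

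\subsection*{The space of pairs}
In \cite{BFM25}, the universal cover of a $3$-manifold with an Anosov flow is identified with the space $W^>$ of pairs of orbits on a common leaf. The fundamental group acts cocompactly on $W^>$, and the closing property turns an element which nearly returns an orbit into one with a hyperbolic fixed point. In that paper these facts are used to show that a pair of orbits cannot nearly return to itself.

We consider pairs of \emph{stable leaves}, which can nearly return. Two nearby stable leaves $L$ and $L'$ are joined by an open set of unstable segments, and each segment is a point of $W^>$. If the flow is not a suspension, this open set may be taken to have a boundary point $z$ in $L$. We approach $z$ by segments whose images in $W^>\cong \wt M$ follow the backward orbit of $z$. Cocompactness gives elements which nearly return both $L$ and $L'$. The closing property gives such an element an attracting fixed leaf near $L$, and if the element moves $L'$ away from $L$, it also has a repelling fixed leaf. The two fixed leaves contain anti-homotopic orbits.

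The main difficulty is that, when we pass to limits, $L'$ may break into several nonseparated leaves. We deal with this in Section \ref{sec_tree}. The exponential growth comes from the fact that strong stable leaves have dimension at least two, so that at each scale there are two ways of approaching the boundary.

\subsection*{Outline}
Section \ref{sec_pairs} introduces the space of pairs and treats flows with a global product structure. Section \ref{sec_product} contains two lemmas on product regions. In Section \ref{sec_tree} we build a binary tree of pairs, and in Section \ref{sec_closing} we close up its branches and prove the results above.

\section{Motivation: pairs of orbits and the product case}\label{sec_pairs}

From now on $\flow$ is an Anosov flow on a manifold $M$ of dimension $d+2$, where $d\geq 2$. Reversing time if necessary, we assume that the strong unstable bundle is one-dimensional.

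We also assume that this bundle is oriented. This costs nothing. If the lift of $\flow$ to a double cover has a cross section, then so does $\flow$, as one sees by averaging a closed $1$-form which is positive on the flow direction. Moreover, anti-homotopic orbits in the cover project to anti-homotopic orbits, and this projection is at most two-to-one on orbits.

Fix an adapted Riemannian metric: for some $\kappa>0$ and all $t\geq0$, the map $\flow^t$ contracts strong stable distances, and expands strong unstable distances, by a factor of at least $e^{\kappa t}$. We work in the universal cover $\wt M$, with deck group $\Gamma$, and write $\flow^t$ for the lifted flow as well. For $x\in\wt M$ we use the following notation:
\begin{itemize}
\item $W^{ss}(x)\cong\R^d$ and $W^{uu}(x)\cong \R$ are the strong leaves of $x$, and $L(x)$ is its weak stable leaf;
\item $d^{ss}$ and $d^s$ are the distances along strong and weak stable leaves, equal to $\infty$ for points on different leaves;
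\item $B(x,R)$ is the open ball of radius $R$ about $x$ in $W^{ss}(x)$;
\item $u_r(x)$ is the point at signed distance $r$ from $x$ along $W^{uu}(x)$.
\end{itemize}
The word \emph{leaf}, on its own, means a weak stable leaf in $\wt M$, and $\cL$ is the space of leaves. We rely on the following classical facts; see also \cite{BM11} for an exposition.

\begin{theorem}[Verjovsky \cite{Ver74}]\label{thm_verjovsky}
With the conventions above:
\begin{enumerate}[label=(\roman*)]
\item\label{item_dense} every leaf projects to a dense subset of $M$;
\item\label{item_once} a strong unstable leaf in $\wt M$ meets each leaf at most once;
\item\label{item_periodic} the map $(t,y)\mapsto \flow^t(y)$ is a homeomorphism $\R\times W^{ss}(x)\to L(x)$, and a nontrivial element of $\Gamma$ which preserves $L(x)$ acts as a nontrivial translation on some orbit in $L(x)$.
\end{enumerate}
\end{theorem}

By \ref{item_once}, a leaf meets each small foliation box in at most one plaque. It is therefore properly embedded, and separates $\wt M$ into a positive and a negative side. The map $r\mapsto L(u_r(x))$ is a homeomorphism from $\R$ onto an open subset $I(x)$ of $\cL$, which we order accordingly. Let $I^>(x)$ be the part with $r>0$. Both sets depend only on the weak unstable leaf of $x$, together with $L(x)$ in the second case.

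The space $\cL$ need not be Hausdorff, but intervals in it are well defined:

\begin{observation}\label{obs_interval}
Suppose that $L<L'$ in $I(x)$, and that both leaves belong to $I(y)$. Then $L<L'$ in $I(y)$, and the interval $[L,L']$ is the same in $I(x)$ and in $I(y)$. In particular, $I(x)\cap I(y)$ is an interval.
\end{observation}

Indeed, $L'$ is on the positive side of $L$, and each leaf between them, in either line, separates $L$ from $L'$. The next observation is our source of anti-homotopic orbits.

\begin{observation}\label{obs_two_fixed}
Let $g\in\Gamma$ satisfy $gp=\flow^t(p)$ with $t>0$. Then $g$ preserves $I(p)$, and moves every other leaf of $I(p)$ toward $L(p)$. If moreover
\[ L(p)<L^*\leq gL^* \]
in some line $I(x)$, then the periodic orbit given by $p$ is anti-homotopic to a periodic orbit.
\end{observation}

\begin{proof}
The point $gu_r(p)=u_r(\flow^t p)$ is on the orbit of $u_{r'}(p)$, where $r'$ has the sign of $r$ and $|r'|\leq e^{-\kappa t}|r|$. This gives the first statement.

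By Observation \ref{obs_interval}, $g$ maps $[L(p),L^*]$ onto $[L(p),gL^*]\subset I(x)$. It lowers the leaves just above $L(p)$, and does not lower $L^*$. So there is a first fixed leaf $L_1\in(L(p),L^*]$, and the leaves just below $L_1$ are moved away from $L_1$. By Theorem \ref{thm_verjovsky}\ref{item_periodic}, $g$ translates an orbit in $L_1$. By the first statement, it translates this orbit backward.
\end{proof}

For $L'\in I^>(x)$, let $\ell(x,L')$ be the number $r>0$ such that $u_r(x)\in L'$. For fixed $L'$, this is a continuous function of $x$ on the open set where it is defined. Along an orbit, it increases from $0$ to $\infty$.

\begin{definition}
The \emph{space of pairs} $W^>$ consists of the pairs $(\alpha,L')$, where $\alpha$ is an orbit in $\wt M$ and $L'\in I^>(x)$ for $x\in\alpha$. We let $m(\alpha,L')$ be the point $x\in\alpha$ at which $\ell(x,L')=1$.
\end{definition}

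The leaf $L'$ determines a second orbit on the weak unstable leaf of $\alpha$, so this is the space of \cite{BFM25}, with stable and unstable exchanged. As in that paper, $m\colon W^>\to\wt M$ is a $\Gamma$-equivariant bijection. We will use it to record pairs as points of $\wt M$, where $\Gamma$ acts cocompactly.

We also record three uniform estimates.

\begin{lemma}\label{lem_uniform}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item\label{item_short} For each $R$ there is $\delta>0$ such that $\ell(x,L')\leq\delta$ implies $L'\in I^>(y)$ for all $y\in B(x,R)$.
\item\label{item_near} For each $C$ there is $\delta>0$ such that $\ell(x,L')\leq C$ implies $L'\in I^>(y)$ for all $y\in B(x,\delta)$.
\item\label{item_detour} There is $\eps_0\in(0,\frac1{10}]$ with the following property. Let $0<\eps\leq\eps_0$, and let $a,b,c$ be points of a strong stable leaf such that $d^{ss}(a,b)\leq3$ and $a,b\notin B(c,2\eps)$. Then $a$ and $b$ are joined in this leaf by a path of length at most $4$ which avoids $B(c,\eps)$.
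\end{enumerate}
\end{lemma}

\begin{proof}
The first two follow from the local product structure and the compactness of $M$. For the third, strong stable leaves have uniformly bounded geometry and dimension at least two. So, for small $\eps$, any two points of the sphere of radius $2\eps$ about $c$ are joined on this sphere by a path of length at most $10\eps$. If a minimizing geodesic from $a$ to $b$ meets the sphere, replace the part between its first and last points on the sphere by such a path.
\end{proof}

Say that $\flow$ is \emph{product} if $I(x)=\cL$ for every $x$. The following result is known; see \cite{Bar95} for dimension three. We include the proof, which is short in terms of pairs.

\begin{proposition}\label{prop_product}
If $\flow$ is product, then it has a global cross section.
\end{proposition}

\begin{proof}
Here $\cL\cong\R$, and $\Gamma$ acts on it preserving orientation and with dense orbits. By Theorem \ref{thm_verjovsky}\ref{item_periodic} and the first part of Observation \ref{obs_two_fixed}, a nontrivial element has at most one fixed point. Solodov's theorem says that such an action is conjugate to an affine action (see \cite{Bar95} or \cite[Section 2.2]{Nav11}). Let $D\colon\cL\to\R$ be an increasing conjugacy, and let $\lambda(g)>0$ be the slope of $g$. Define
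\[ \beta(x)=\log\bigl(D(L(u_1(x)))-D(L(x))\bigr). \]
Then $\beta(gx)=\beta(x)+\log\lambda(g)$. The function $\beta\circ\flow^1-\beta$ is continuous and $\Gamma$-invariant. It is negative, because $\flow^1$ expands unstable segments. So the class $-\log\lambda\in H^1(M;\R)$ is positive on the asymptotic cycle of every invariant probability measure, and there is a cross section by \cite{Sch57}.
\end{proof}

\section{Product regions in a flow which is not product}\label{sec_product}

In this section and the next, we assume that $\flow$ is not product. If $I(x)=I(z)$ whenever $z\in W^{ss}(x)$, then $I(x)$ would be locally constant on $\wt M$, hence equal to $\cL$. So, after possibly reversing the orientation of the unstable bundle, we can fix
\begin{equation}\label{eq_failure}
x_0\in\wt M,\qquad z_0\in W^{ss}(x_0),\qquad L_0'\in I^>(x_0)\smallsetminus I^>(z_0).
\end{equation}

Our first lemma says that a product region over a stable ball is short somewhere. It plays the role that the absence of infinite product regions plays in \cite{Fen98,BFM25}.

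\begin{lemma}[Product regions have a low point]\label{lem_low}
There is $C_0$ such that every ball $B(x,\frac12)$ contains a point $y$ with the following property. If a leaf $L'$ belongs to $I^>(b)$ for all $b\in B(x,\frac12)$, then $\ell(y,L')\leq C_0$.
\end{lemma}

\begin{proof}
Let $r_0=\ell(x_0,L_0')+1$. There are an open neighborhood $V$ of $x_0$ and $R>0$ such that, for each $x'\in V$,
\begin{itemize}
\item $L_0'\in I^>(x')$ and $\ell(x',L_0')< r_0$, and
\item $W^{uu}(z_0)$ meets $L(x')$ on the orbit of a point $z'\in B(x',R)$.
\end{itemize}

Let $x'\in V$, and suppose that $L'\in I^>(b)$ for all $b\in B(x',R)$. We claim that $\ell(x',L')\leq r_0$. Otherwise $L_0'$ lies between $L(x')$ and $L'$. These two leaves belong to $I(z')=I(z_0)$, so $L_0'\in I(z_0)$ by Observation \ref{obs_interval}. As $L_0'$ is on the positive side of $L(z_0)=L(x_0)$, this contradicts \eqref{eq_failure}. By equivariance, the claim holds for all $x'\in\Gamma V$.

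By Theorem \ref{thm_verjovsky}\ref{item_dense} and compactness, there is $D$ such that every point of $\wt M$ is within $d^s$-distance $D$ of a point of $\Gamma V$. Fix a large $T_0$, and choose $x'\in\Gamma V$ within $d^s$-distance $D$ of $\flow^{-T_0}(x)$. For some $s$, bounded in terms of $D$, the point $y=\flow^{T_0+s}(x')$ lies in $W^{ss}(x)$. If $T_0$ is large in terms of $D$ and $R$, then
\[ \flow^{T_0+s}(B(x',R))\subset B(x,\tfrac12). \]
The claim now applies to every leaf $L'$ as in the statement. Since $T_0+s$ is bounded, so is $\ell(y,L')$.
\end{proof}

The second lemma is a version of an argument of Verjovsky: if holonomy is defined on the boundary of a bounded set, then it is defined inside.

\begin{lemma}\label{lem_unbounded}
Let $L'\in I^>(x)$. Every connected component of the closed set
\[ K=\{y\in W^{ss}(x) \mid L'\notin I^>(y)\} \]
is unbounded.
\end{lemma}

\begin{proof}
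Suppose that $K$ has a compact component. Then there is a bounded open set $N\subset W^{ss}(x)$ which meets $K$, and whose boundary does not. Write $L=L(x)$. Consider the leaves in $(L,L']$ which belong to $I^>(y)$ for every $y\in\overline N$. They form an initial segment. This segment is nonempty by Lemma \ref{lem_uniform}\ref{item_short}, is open since $\overline N$ is compact, and does not contain $L'$. So it equals $(L,L_1)$ for some $L_1\leq L'$.

The space of orbits in any leaf is homeomorphic to $\R^d$. Every unstable leaf through $\partial N$ meets $L_1$, and the orbits obtained in this way lie in a closed ball $E$ in the orbit space of $L_1$. Choose $L''\in (L,L_1)$ so close to $L_1$ that every unstable leaf through $E$ meets $L''$. Sliding along unstable leaves gives embeddings $h$ of $\overline N$ and $k$ of $E$ into the orbit space of $L''$, with $h(\partial N)\subset k(E)$.

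By invariance of domain, the frontier of the compact set $h(\overline N)$ is contained in $h(\partial N)$. The complement of $k(E)$ is connected and unbounded, and misses this frontier. Hence $h(\overline N)\subset k(E)$. But then every unstable leaf through $\overline N$ meets $L_1$, contrary to the definition of $L_1$.
\end{proof}

\section{A tree of pairs}\label{sec_tree}

We first fix constants. Take $C_0$ from Lemma \ref{lem_low}, and let $\delta\in(0,1)$ be given by Lemma \ref{lem_uniform}\ref{item_near} for $C=C_0$. Set $\eps=\min(\eps_0,\delta/4)$, and choose $T\geq 1$ such that
\[ \Lambda:=e^{\kappa T}\geq 100/\eps. \]
On any strong stable leaf, define metrics
\[ \rho_n(a,b)=d^{ss}(\flow^{-nT}a,\flow^{-nT}b), \qquad n\geq 0. \]
They satisfy $\rho_{n+1}\geq\Lambda\rho_n$. We write $B_n(a,R)$ for the open $\rho_n$-ball of radius $R$ about $a$.

The goal of this section is the following proposition. In it, $\nu$ ranges over the finite words in the letters $0$ and $1$, and $|\nu|$ is the length of $\nu$.

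\begin{proposition}\label{prop_tree}
There are a constant $C$, a leaf $L'$, and points $y_\nu$ of a single strong stable leaf, such that $L'\in I^>(y_\nu)$ and the following hold. Write $n=|\nu|$ and $x_\nu=\flow^{-nT}(y_\nu)$, and let $w_\nu$ be the point $W^{uu}(x_\nu)\cap L'$.
\begin{enumerate}[label=(\roman*)]
\item\label{item_height} $1/C\leq\ell(x_\nu,L')\leq C$.
\item\label{item_branch} $\rho_n(y_\nu,y_{\nu i})\leq5$ for $i=0,1$, and $\rho_n(y_{\nu0},y_{\nu1})\geq\eps/2$.
\item\label{item_steps} $d^s(w_\nu,w_{\nu i})\leq C$ for $i=0,1$.
\end{enumerate}
\end{proposition}

Conditions \ref{item_height} and \ref{item_branch} already imply that $w_\nu$ and $w_{\nu i}$ are at bounded distance in $\wt M$. The point of \ref{item_steps} is that they are also at bounded distance \emph{in the leaf} $L'$, so that they remain on a common leaf when we take limits. What could prevent this is the following configuration.

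\begin{definition}
A \emph{fork} consists of a connected open subset $U$ of a strong stable leaf, contained in a leaf $L$, two points $a_1,a_2\in U$, and distinct leaves $L_1\in I^>(a_1)$ and $L_2\in I^>(a_2)$, such that the open intervals $(L,L_1)$ and $(L,L_2)$ are equal and are contained in $I^>(y)$ for every $y\in U$.
\end{definition}

If there are no forks, we obtain \ref{item_steps} by compactness. If there is one, we build the tree inside it, and use the nonseparated leaves themselves to obtain \ref{item_steps}.

\subsection{The case without forks}

\begin{lemma}\label{lem_no_fork}
Suppose there are no forks. For every $A\geq1$ there is $D$ with the following property. Let $Q$ be a connected subset of a strong stable leaf, of diameter at most $A$. Let $L'$ be a leaf which belongs to $I^>(y)$ for all $y$ at $d^{ss}$-distance less than $\frac12$ from $Q$. If $a_1,a_2\in Q$ satisfy $1/A\leq\ell(a_i,L')\leq A$, then
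\[ d^s\bigl(W^{uu}(a_1)\cap L',\ W^{uu}(a_2)\cap L'\bigr)\leq D. \]
\end{lemma}

\begin{proof}
Suppose not, and take examples $Q_j,L'_j,a_{1,j},a_{2,j}$ for which the distance between the points $w_{i,j}=W^{uu}(a_{i,j})\cap L'_j$ tends to infinity. After applying elements of $\Gamma$ and passing to a subsequence, we may assume that $a_{i,j}\to a_i$, that $w_{i,j}\to w_i=u_{r_i}(a_i)$ with $r_i>0$, and that the closures of the $Q_j$ converge to a compact connected set $Q\subset W^{ss}(a_1)$. Let $L=L(a_1)$ and $L_i=L(w_i)$.

First, $L_1\neq L_2$. Otherwise, a path in $L_1$ from $w_1$ to $w_2$ can be pushed to a path of bounded length in $L'_j$, from $w_{1,j}$ to a point near $w_2$. As $L'_j$ meets a foliation box around $w_2$ in a single plaque, this point is close to $w_{2,j}$ in $L'_j$, a contradiction. Now $L'_j$ converges to both $L_1$ and $L_2$, so these two leaves do not lie in a common line $I(x)$. In particular $L_1\notin I(a_2)$ and $L_2\notin I(a_1)$.

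Let $U$ be the open $\frac14$-neighborhood of $Q$ in $W^{ss}(a_1)$. Let $b\in U$ and $L''\in(L,L_i)$. For large $j$, the leaf $L''$ lies between $L(a_{i,j})$ and $L'_j$. Also, $W^{uu}(b)$ meets $L(a_{i,j})$ on the orbit of a point at $d^{ss}$-distance less than $\frac12$ from $Q_j$, so it meets $L'_j$. By Observation \ref{obs_interval}, it meets $L''$. Thus $(L,L_i)\subset I^>(b)$ for $i=1,2$ and all $b\in U$.

In particular, $(L,L_2)$ is an initial segment of $I^>(a_1)$. It does not contain $L_1$, since $L_1\notin I(a_2)$. So $(L,L_2)\subset(L,L_1)$, and by symmetry the two intervals are equal. We have found a fork.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_tree} when there are no forks]
Let $L'=L'_0$ be as in \eqref{eq_failure}. Let $S$ be the image of $W^{ss}(x_0)$ under the flow at a negative time, and let
\[ K=\{y\in S\mid L'\notin I^>(y)\}. \]
This closed set is neither empty nor all of $S$. If the time is sufficiently negative, there is a point $c_\emptyset\in S$ with $\rho_0(c_\emptyset,K)=1$.

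We choose inductively points $c_\nu$ with $\rho_n(c_\nu,K)=1$, where $n=|\nu|$. Given $c_\nu$, note that $\rho_{n+1}(c_\nu,K)\geq\Lambda>1$. Take a path of $\rho_n$-length $1$ from $c_\nu$ to $K$, and let $c_{\nu0}$ be its first point at $\rho_{n+1}$-distance $1$ from $K$. Then $\rho_n(c_\nu,c_{\nu0})\geq1-1/\Lambda\geq2\eps$.

By Lemma \ref{lem_unbounded}, there is $k\in K$ with $\rho_n(c_\nu,k)=3$, and so with $\rho_n(k,c_{\nu0})\geq2$. Lemma \ref{lem_uniform}\ref{item_detour} gives a path from $c_\nu$ to $k$, of $\rho_n$-length at most $4$, which avoids $B_n(c_{\nu0},\eps)$. Let $c_{\nu1}$ be its first point at $\rho_{n+1}$-distance $1$ from $K$. Then
\[ \rho_n(c_\nu,c_{\nu i})\leq4,\qquad \rho_n(c_{\nu0},c_{\nu1})\geq\eps. \]

The ball $B_n(c_\nu,\frac12)$ misses $K$. By Lemma \ref{lem_low}, it contains a point $y_\nu$ with $\ell(x_\nu,L')\leq C_0$. Since $\rho_n(y_\nu,K)<2$, Lemma \ref{lem_uniform}\ref{item_short} gives a uniform lower bound for $\ell(x_\nu,L')$. This proves \ref{item_height}. Condition \ref{item_branch} follows from the displayed inequalities, as $\rho_n(y_{\nu i},c_{\nu i})\leq 1/(2\Lambda)$.

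Finally, let $Q$ be the union of $B_n(c_\nu,\frac12)$, of $B_{n+1}(c_{\nu i},\frac12)$, and of the chosen path from $c_\nu$ to $c_{\nu i}$. This set is connected and contains $y_\nu$ and $y_{\nu i}$. For $\rho_{n+1}$, it has uniformly bounded diameter and is at distance at least $\frac12$ from $K$. Lemma \ref{lem_no_fork}, applied to $\flow^{-(n+1)T}(Q)$, bounds $d^s(\flow^{-T}w_\nu,w_{\nu i})$. This gives \ref{item_steps}.
\end{proof}

\subsection{The case of a fork}

\begin{proof}[Proof of Proposition \ref{prop_tree} when there is a fork]
Fix a fork $(U,a_1,a_2,L_1,L_2)$, and set $J=(L,L_1)=(L,L_2)$ and $L'=L_1$. For $y\in U$, the interval $J$ is an initial segment of $I^>(y)$. If $J\neq I^>(y)$, we call the first leaf of $I^>(y)$ after $J$ the \emph{top} of $y$. Thus $y$ has top $L_1$ exactly when $L_1\in I^>(y)$.

Say that $y\in U$ is \emph{$n$-low} if it has a top $L''$ and $\ell(\flow^{-nT}y,L'')\leq C_0$. We have two facts.
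\begin{enumerate}[label=(\Alph*)]
\item\label{item_A} Every ball $B_n(y,\frac12)\subset U$ contains an $n$-low point. Indeed, the point given by Lemma \ref{lem_low} works for all the leaves of $J$ at once.
\item\label{item_B} If $y$ is $n$-low, then all points of $B_n(y,\delta)\cap U$ have the same top as $y$. This is the choice of $\delta$.
\end{enumerate}
Define an \emph{$n$-edge} to be a pair $(y,y^*)$ of $n$-low points with $\rho_n(y,y^*)\leq2$, such that the top of $y$ is $L_1$ and the top of $y^*$ is not.

\begin{claim}\label{claim_edge}
Let $\gamma$ be a path from $a$ to $a^*$ whose $\frac12$-neighborhood for $\rho_n$ lies in $U$. Suppose that all points of $B_n(a,\frac12)$ have top $L_1$, and that no point of $B_n(a^*,\frac12)$ does. Then there is an $n$-edge $(y,y^*)$ with $\rho_n(y,\gamma)<\frac12$.
\end{claim}

To see this, choose points along $\gamma$, from $a$ to $a^*$, with consecutive ones at $\rho_n$-distance at most $1$. By \ref{item_A}, there is an $n$-low point at $\rho_n$-distance less than $\frac12$ from each. The first has top $L_1$ and the last does not, so some two consecutive ones form an $n$-edge.

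Apply the claim to a fixed path in $U$ from $a_1$ to $a_2$, with $n$ large. This gives an $n$-edge $(y,y^*)$ with $B_n(y,20)\subset U$. Replacing the fork by its image under $\flow^{-nT}$, we may assume that $n=0$. Call this edge $(y_\emptyset,y^*_\emptyset)$.

Suppose that we have an $n$-edge $(y_\nu,y^*_\nu)$, where $n=|\nu|$. By \ref{item_B}, the top is constant on $B_{n+1}(y_\nu,\frac12)$ and on $B_{n+1}(y_\nu^*,\frac12)$. So the claim, with $n+1$ in place of $n$, applies to every path from $y_\nu$ to $y_\nu^*$ of $\rho_n$-length at most $4$. A minimizing path gives an $(n+1)$-edge $(y_{\nu0},y_{\nu0}^*)$. Its two points have different tops and are at $\rho_n$-distance at most $2/\Lambda$. By \ref{item_B} again, the $\rho_n$-distance from $y_{\nu0}$ to each of $y_\nu$ and $y^*_\nu$ is at least $\delta-2/\Lambda\geq2\eps$. Lemma \ref{lem_uniform}\ref{item_detour} therefore gives a second path from $y_\nu$ to $y_\nu^*$, of $\rho_n$-length at most $4$, which avoids $B_n(y_{\nu0},\eps)$. From it we obtain an $(n+1)$-edge $(y_{\nu1},y^*_{\nu1})$.

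Condition \ref{item_branch} holds by construction. It implies that all the $y_\nu$ lie in $B_0(y_\emptyset,6)$, so the paths and balls used above do stay in $U$. The upper bound in \ref{item_height} holds because $y_\nu$ is $n$-low. The lower bound follows from Lemma \ref{lem_uniform}\ref{item_short}, since $L_1\notin I^>(y_\nu^*)$.

It remains to prove \ref{item_steps}. Let $w_\nu^*$ be the point where $W^{uu}(\flow^{-nT}y_\nu^*)$ meets the top of $y_\nu^*$. The points $w_\nu$, $w_\nu^*$ and $w_{\nu i}$ are at uniformly bounded distance from each other in $\wt M$. Suppose that $d^s(w_{\nu_j},w_{\nu_ji_j})\to\infty$. Passing to a subsequence, choose $g_j\in\Gamma$ such that $g_jw_{\nu_j}\to w$ and $g_jw_{\nu_j}^*\to w^*$.

For large $j$, we have $g_jL_1\in I(w)$ and $g_jL(w^*_{\nu_j})\in I(w^*)$. These two leaves are distinct, and each is a limit of the leaves at the upper end of $g_jJ$. Since $I(w)$ and $I(w^*)$ are open in $\cL$, the upper end of $g_jJ$ lies in both. Since $I(w^*)$ is Hausdorff, it does not contain $g_jL_1$. Therefore $g_jL_1$ is the upper endpoint, in $I(w)$, of the interval $I(w)\cap I(w^*)$. In particular it does not depend on $j$.

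So the points $g_jw_{\nu_j}$ and $g_jw_{\nu_ji_j}$ lie in a fixed compact subset of $\wt M$, and on a fixed leaf. Leaves are properly embedded, so the distance between these points in the leaf is bounded. This is a contradiction.
\end{proof}

\section{The closing property and the proofs of the main results}\label{sec_closing}

We now pass from the tree to a compact dynamical system, in which we can use recurrence. Assume that $\flow$ is not product, and keep the notation of Proposition \ref{prop_tree}.

\subsection{Chains of pairs}

\begin{definition}
A \emph{$C'$-chain} is a sequence $\omega=(z,m_0,m_1,\dots)$ of points of $\wt M$ such that, for all $n\geq0$,
\[ d^s(m_n,\flow^{-nT}z)\leq C' \qquad\text{and}\qquad d^s(u_1(m_n),u_1(m_{n+1}))\leq C'. \]
We write $\theta(\omega)$ for the leaf which contains all the points $u_1(m_n)$.
\end{definition}

In terms of $W^>$, a chain is a sequence of pairs joining the same two leaves, $L(z)$ and $\theta(\omega)$, which follows the backward orbit of $z$.

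Let $\wt X$ be the set of $C'$-chains, with the product topology. The condition $d^s\leq C'$ is closed, and each $m_n$ is confined to a compact set determined by $z$. So $X=\wt X/\Gamma$ is compact and metrizable. The shift
\[ \sigma(z,m_0,m_1,\dots)=(\flow^{-T}z,m_1,m_2,\dots) \]
descends to $X$. The first coordinate gives a continuous map $\pi\colon X\to M$ with $\pi\circ\sigma=f\circ\pi$, where $f=\flow^{-T}$.

\begin{lemma}\label{lem_entropy}
If $C'$ is large enough, the restriction of $f$ to $\pi(X)$ has positive topological entropy.
\end{lemma}

\begin{proof}
Let $\xi$ be an infinite binary word, and let $\xi|n$ be its initial subword of length $n$. By Proposition \ref{prop_tree}\ref{item_branch}, the points $y_{\xi|n}$ converge to a point $z_\xi$, with
\[ \rho_n(y_{\xi|n},z_\xi)\leq6,\qquad \rho_n(y_{\xi|n+1},z_\xi)\leq 5\sum_{j\geq1}\Lambda^{-j}\leq\eps/10. \]
Let $m_n$ be the image under $m\colon W^>\to\wt M$ of the pair formed by the orbit of $y_{\xi|n}$ and the leaf $L'$. By Proposition \ref{prop_tree}\ref{item_height}, $m_n$ is obtained from $x_{\xi|n}$ by flowing for a uniformly bounded time, and $u_1(m_n)$ is obtained from $w_{\xi|n}$ in the same way. By Proposition \ref{prop_tree}\ref{item_steps}, $(z_\xi,m_0,m_1,\dots)$ is a $C'$-chain, for some $C'$ independent of $\xi$.

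If $\xi$ and $\xi'$ first differ in their $(n+1)$-st letter, then
\[ \eps/4\leq\rho_n(z_\xi,z_{\xi'})\leq11. \]
Strong stable disks of radius $11$ embed in $M$ and vary continuously. So there is $\eps'>0$ such that two points at $d^{ss}$-distance between $\eps/4$ and $11$ project to points of $M$ at distance more than $\eps'$. Thus, for each $n$, the set $\pi(X)$ contains $2^n$ points which are $(n,\eps')$-separated for $f$.
\end{proof}

Fix such a $C'$. We will use the Anosov closing lemma \cite{Bow72} in the following form. For every $\eta>0$ there is $\eta'>0$ such that, if $g\in\Gamma$, $t\geq1$ and $d(gx,\flow^tx)<\eta'$, then there are $p\in\wt M$ and $t'$ with
\[ gp=\flow^{t'}(p),\qquad |t'-t|<\eta,\qquad d(\flow^sp,\flow^sx)<\eta \ \text{ for } 0\leq s\leq t. \]

\begin{lemma}[Closing a chain]\label{lem_close}
Let $\omega=(z,m_0,m_1,\dots)\in\wt X$ and $\eta>0$. There is an open neighborhood $V$ of $\omega$, which embeds in $X$ and on which $\theta$ is a continuous function with values in $I(m_0)$, with the following property. Suppose that $\omega'\in V$, $n\geq1$ and $g\in\Gamma$ satisfy
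\[ g\sigma^n\omega'\in V\qquad\text{and}\qquad\theta(\omega')\leq\theta(g\sigma^n\omega'). \]
Then there is a point $q\in M$, on one of the orbits counted by $N_\flow(nT+1)$, such that $d(f^jq,f^j\pi(\omega'))<\eta$ for $0\leq j\leq n$.
\end{lemma}

\begin{proof}
Identify $I(m_0)$ with $\R$ by arc length, so that $L(z)=0$ and $\theta(\omega)=1$. We may assume that $\eta<1$, and that every point within $2\eta$ of $z$ is on a leaf of $(-\frac14,\frac14)$. Choose $V$ so small that $\theta>\frac12$ on $V$, and that the first coordinates of its elements are within $\min(\eta,\eta'/2)$ of $z$.

Let $z'$ be the first coordinate of $\omega'$, and let $x=\flow^{-nT}(z')$. Then $gx$ is the first coordinate of $g\sigma^n\omega'$, so $d(gx,\flow^{nT}x)<\eta'$. The closing lemma gives a point $p$ whose orbit is translated forward by $g$, by a time less than $nT+1$. The point $\flow^{nT}(p)$ is within $\eta$ of $z'$. Let $q$ be its projection to $M$; it satisfies the required estimate.

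Set $L^*=\theta(\omega')$. The shift does not change $\theta$, so $gL^*=\theta(g\sigma^n\omega')$. In the line $I(m_0)$ we therefore have
\[ L(p)<\tfrac14<L^*\leq gL^*. \]
By Observation \ref{obs_two_fixed}, the orbit of $q$ is anti-homotopic to a periodic orbit.
\end{proof}

\subsection{Proofs of the main results}

The count below follows Katok's method for producing periodic orbits from a measure of positive entropy \cite{Kat80}. The additional point is to arrange the inequality in Lemma \ref{lem_close}.

\begin{proof}[Proof of Theorem \ref{thm_growth}]
By Proposition \ref{prop_product}, $\flow$ is not product, so the constructions above apply. By Lemma \ref{lem_entropy} and the variational principle, there is an ergodic $f$-invariant probability measure $\mu$ on $\pi(X)$ with entropy $h>0$. Lift it to an ergodic $\sigma$-invariant probability measure $\hat\mu$ on $X$.

For $x\in M$, write $D_n(x,r)$ for the set of $y$ such that $d(f^jx,f^jy)\leq r$ for $0\leq j<n$. The function
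\[ x\longmapsto \liminf_{n\to\infty}-\frac1n\log\mu(D_n(x,r)) \]
does not increase under $f$, so it is almost everywhere constant. By the Brin--Katok theorem \cite{BK83}, this constant tends to $h$ as $r\to0$. Fix $r$ for which it exceeds $h/2$. Then the sets
\[ G_n=\{x\in M\mid \mu(D_n(x,r))\leq e^{-hn/2}\} \]
satisfy $\mu(G_n)\to1$. Choose $\eta>0$ with $(2+v)\eta<r$, where $v$ is the maximal speed of the flow.

Apply Lemma \ref{lem_close} to a lift of a point in the support of $\hat\mu$, and identify the resulting neighborhood $V$ with its image in $X$. Let $c$ be a median of $\theta$ for the restriction of $\hat\mu$ to $V$. Then both
\[ V_1=V\cap\{\theta\leq c\}\qquad\text{and}\qquad V_2=V\cap\{\theta\geq c\} \]
have positive measure. Let $A_n$ be the set of $\omega'\in V_1$ such that $\pi(\omega')\in G_n$, and such that $\sigma^{n'}\omega'\in V_2$ for some $n'\in[n,2n]$. Almost every point visits $V_2$ with positive frequency. So $\hat\mu(A_n)\geq\hat\mu(V_1)/2$ for large $n$.

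Let $F_n$ be a maximal $(n,r)$-separated subset of $\pi(A_n)$. The sets $D_n(x,r)$, for $x\in F_n$, cover $\pi(A_n)$, and each has measure at most $e^{-hn/2}$. Hence
\[ \#F_n\geq\tfrac12\hat\mu(V_1)\,e^{hn/2}. \]
To each $x\in F_n$, Lemma \ref{lem_close} assigns a point $q(x)$ on an orbit counted by $N_\flow(2nT+1)$, which follows $x$ to within $\eta$ for $n$ iterates of $f$. If $q(x')=\flow^s(q(x))$ with $|s|\leq\eta$, then $x'\in D_n(x,r)$ by the choice of $\eta$, so $x'=x$. Each orbit thus contains $q(x)$ for at most $(2nT+1)/\eta+1$ points $x\in F_n$. We conclude that
\[ \liminf_{t\to\infty}\frac1t\log N_\flow(t)\geq\frac{h}{4T}>0. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main} and Corollaries \ref{cor_dim4} and \ref{cor_soft}]
A suspension has no anti-homotopic orbits, and this property is invariant under orbit equivalence. Conversely, suppose that $\flow$ has none. By Theorem \ref{thm_growth}, it has a global cross section, which we may take to be connected. The return map is a codimension one Anosov diffeomorphism. By the theorem of Franks and Newhouse \cite{Fra70,New70}, it is topologically conjugate to a hyperbolic toral automorphism. This proves Theorem \ref{thm_main}, and Corollary \ref{cor_dim4} is the case of dimension four.

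In each case of Corollary \ref{cor_soft}, the elements representing periodic orbits lie in a subset of $\pi_1(M)$ which is invariant under conjugation and positive powers, and is disjoint from its set of inverses. So there are no anti-homotopic orbits, and Theorem \ref{thm_main} applies.
\end{proof}

\end{document}
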